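\documentclass[12pt,a4paper]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm,bbm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\FK}{\mathsf{FK}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rh}{\mathrm{h}}
\newcommand{\rv}{\mathrm{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbbm{1}_{\{#1\}}}

\title{Stability of the first-order transition\\ in the planar Potts model}
\author{Claude}
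\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $q$-state Potts model on the square lattice has a first-order phase transition when $q\geq 5$. The proofs that reach all such $q$ use an exact mapping to the six-vertex model, which is destroyed by an external field or by a next-nearest-neighbour coupling. We prove, for every $q\geq 5$, that the first-order transition survives every small translation-invariant perturbation with exponential decay, whatever its sign or symmetry. This was known only for large $q$. We also find all translation-invariant Gibbs measures of the perturbed model and establish the Gibbs phase rule. The last two results hold as well for all $q\geq 2$ at every temperature below the critical one.

We pass from the self-dual point to its neighbourhood by a finite-size criterion, as Aoun, Dober and Glazman did for the Ashkin--Teller model. Our criterion allows for several coexisting phases, and we verify it using FK-percolation.
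\end{abstract}

\section{Introduction}\label{sec:intro}

The Potts model was introduced in 1952 as a version of the Ising model with $q$ colours. We study it in the presence of an additional interaction $\Phi$. For a finite set $\Lambda\subset\bbZ^2$, a configuration $\sigma\in\{1,\dots,q\}^\Lambda$ has probability
\begin{equation}\label{eq:potts}
\frac{1}{Z(\Lambda,\beta,\Phi)}\cdot\exp\Big[\beta\sum_{xy\subset\Lambda}\ind{\sigma_x=\sigma_y}+\sum_{X\subset\Lambda}\Phi_X(\sigma)\Big].
\end{equation}
The first sum runs over edges and the second over finite connected sets. Each $\Phi_X$ is a real function of the spins in $X$, and the family $\Phi=(\Phi_X)$ is translation-invariant. We fix an arbitrary $a>0$ and work in the Banach space $\calB$ of all $\Phi$ with
\[
\|\Phi\|:=\sum_{X\ni 0}e^{a|X|}\|\Phi_X\|_\infty<\infty .
\]
Every finite-range interaction can be written in this form. Basic examples are the external field $\Phi_{\{x\}}=h\ind{\sigma_x=1}$, next-nearest-neighbour couplings of either sign, and plaquette interactions. We denote by $\mathsf N\in\calB$ the nearest-neighbour interaction $\ind{\sigma_x=\sigma_y}$.

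For $\Phi=0$, the phase transition occurs at the self-dual point $\beta_c=\log(1+\sqrt q)$~\cite{BD}. Baxter~\cite{Bax} predicted that it is of first order when $q>4$. This was proved by Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion~\cite{DGHMT}, and a short proof was found by Ray and Spinka~\cite{RS}. Both arguments go through the six-vertex model and need the exact form of the interaction. On the other hand, a first-order transition is expected to be robust. For instance, it should persist along a line in the $(\beta,h)$-plane~\cite{Gol}. We prove this robustness for all $q\geq5$ and all small $\Phi$.

The results are stated in infinite volume. The \emph{pressure} $\psi(\beta,\Phi)$ is the limit of $|\Lambda|^{-1}\log Z(\Lambda,\beta,\Phi)$ along squares. A \emph{phase} is an ergodic translation-invariant Gibbs measure; every translation-invariant Gibbs measure is a mixture of phases. We identify a translation-invariant measure $\mu$ with the linear functional
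\[
\mu(\Psi):=\sum_{X\ni0}\frac{\mu(\Psi_X)}{|X|},\qquad\Psi\in\calB,
\]
which determines it. For $\Phi=0$, let $\mu_0$ be the phase obtained from free boundary conditions and $\mu_1,\dots,\mu_q$ those obtained from monochromatic ones. At $\beta_c$ and for $q\geq 5$, the latent heat $\Delta:=\mu_1(\mathsf N)-\mu_0(\mathsf N)$ is positive~\cite{DGHMT}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $q\geq5$. There exist $\delta,\delta'>0$ such that, for every $\Phi$ with $\|\Phi\|<\delta'$, there is a point $\beta_t=\beta_t(\Phi)\in(\beta_c-\delta,\beta_c+\delta)$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item for $\beta\in(\beta_c-\delta,\beta_t)$, there is exactly one phase;
\item at $\beta_t$, there are at least two phases and $\partial_\beta\psi$ has a jump. As $\Phi\to0$, the jump tends to $\Delta$ and
\[
\beta_t(\Phi)=\beta_c-\tfrac1\Delta\max_{1\leq i\leq q}\big(\mu_i(\Phi)-\mu_0(\Phi)\big)+o(\|\Phi\|);
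\]
\item the number of phases at $\beta_t$ equals $q+1$ if $\Phi$ is invariant under permutations of the colours, $2$ if $\Phi$ is a field $h>0$, and $q$ if $\Phi$ is a field $h<0$.
\end{enumerate}
\end{theorem}

Statements of this kind were available for large $q$, where one can use reflection positivity~\cite{KS} or Pirogov--Sinai theory~\cite{BKL,LMMRS}; see~\cite{BBL,BBCK} for external fields. In the full range $q>4$, discontinuity was extended to isoradial graphs by the star-triangle transformation~\cite{DLM}, and the Gibbs measures~\cite{GM} and interfaces~\cite{DGO} at $\beta_c$ are well understood. These works concern the planar nearest-neighbour interaction. To our knowledge, Theorem~\ref{thm:main} is new already for $q=5$ and a small field, or a small ferromagnetic next-nearest-neighbour coupling.

Our strategy comes from the work of Aoun, Dober and Glazman~\cite{ADG} on the Ashkin--Teller model. They start from exponential decay at a self-dual point, known only under special boundary conditions. They upgrade it to an estimate in a single finite box, and this estimate survives a change of parameters by continuity (the $\varphi_\beta(S)$ argument, see~\cite{DT}). Their criterion cannot be used here as it stands. It asks for decay under all boundary conditions, which is false when phases coexist, and it relies on the FKG inequality, which fails for general $\Phi$.

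We introduce instead a criterion $\FC(L,\eps)$ on the partition function of an $L\times L$ box, viewed as a function of the boundary data. Roughly speaking, it says that this function is a sum of one term per phase, up to a relative error $\eps$, and that each term carries correlations only around the corners of the box. The definition is in Section~\ref{sec:criterion}. Call $(q,\beta_0)$ a \emph{coexistence point}, with index set $I$, in each of the two cases
\[
q\geq5,\ \ \beta_0=\beta_c,\ \ I=\{0,1,\dots,q\}
\qquad\text{and}\qquad
q\geq2,\ \ \beta_0>\beta_c,\ \ I=\{1,\dots,q\}.
\]
In both cases, the phases $(\mu_i)_{i\in I}$ at $\beta_0$ are distinct.

\begin{proposition}\label{prop:criterion}
At every coexistence point and for every $\eps>0$, the criterion $\FC(L,\eps)$ holds for arbitrarily large $L$.
\end{proposition}

The criterion turns the model, and all its small perturbations, into a contour model to which Pirogov--Sinai theory~\cite{PS,Zah} applies. The small parameter is provided by the size of the box, so neither $q$ nor $\beta_0$ needs to be large.

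Several ingredients have earlier counterparts. In the uniqueness regime, finite-size conditions go back to Dobrushin and Shlosman~\cite{DS}, and summing successively over faces, sides and corners is the method of Olivieri and Picco~\cite{OP}. Tensors with correlations only around corners are known in physics as corner double-line tensors~\cite{GW}. Kennedy and Rychkov~\cite{KR} used tensor networks to treat first-order transitions rigorously at very low temperature. As in~\cite[Section~6]{ADG}, which follows~\cite{CM,CIV}, we reach favourable boundary conditions by a surgery that costs less than exponential decay gains.

Theorem~\ref{thm:main} follows from a description of the whole phase diagram near a coexistence point.

\begin{theorem}\label{thm:diagram}
Let $(q,\beta_0)$ be a coexistence point. There exist a ball $\mathcal U\subset\calB$ centred at $0$ and $C^1$ functions $(f_i)_{i\in I}$ on $\mathcal U$, with $f_i(0)=\psi(\beta_0,0)$ and $Df_i(0)=\mu_i$, such that, for every $\Phi\in\mathcal U$:
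\begin{enumerate}[label=(\roman*)]
\item $\psi(\beta_0,\Phi)=\max_{i\in I}f_i(\Phi)$;
\item the phases at $(\beta_0,\Phi)$ are exactly the functionals $Df_i(\Phi)$ with $f_i(\Phi)=\psi(\beta_0,\Phi)$, and these are distinct.
\end{enumerate}
\end{theorem}

The last result is the Gibbs phase rule. Let $\mathsf H_j$ be the field $\ind{\sigma_x=j}$, for $1\leq j\leq q-1$, and set $\mathsf H_0:=\mathsf N$. For $t=(t_j)_{j\in I\setminus\{q\}}$, write $\Phi^t:=\Phi+\sum_jt_j\mathsf H_j$.

\begin{theorem}\label{thm:rule}
Let $(q,\beta_0)$ be a coexistence point. There is a neighbourhood $\mathcal O$ of $0$ in $\mathbb R^{|I|-1}$ such that the following holds for all small enough $\Phi$. For each non-empty $J\subset I$, the set of $t\in\mathcal O$ for which the phases at $(\beta_0,\Phi^t)$ are exactly those indexed by $J$ is a non-empty $C^1$ manifold of codimension $|J|-1$. For $J=I$, it is a single point.
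\end{theorem}

In particular, the Ising model at any $\beta_0>\beta_c$, with a small interaction that breaks the spin-flip symmetry, has two phases for exactly one small value of the field. The classical theory~\cite{PS} gives this for large $\beta_0$. The neighbourhoods in Theorems~\ref{thm:main}--\ref{thm:rule} depend on $(q,\beta_0,a)$, and we do not estimate their size.

\paragraph{Organisation of the article.}
In Section~\ref{sec:reduction}, we define the criterion and deduce the three theorems from Proposition~\ref{prop:criterion}. The rest of the article concerns the unperturbed model. Section~\ref{sec:input} collects estimates that come from FK-percolation. Section~\ref{sec:torus} shows that a large torus is typically filled by a single phase. In Section~\ref{sec:proof}, we prove Proposition~\ref{prop:criterion}. Appendix~\ref{sec:PS} proves the version of Pirogov--Sinai theory that we use.

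\section{From Proposition~\ref{prop:criterion} to Theorems~\ref{thm:main}--\ref{thm:rule}}\label{sec:reduction}

From now on, a coexistence point $(q,\beta_0)$ is fixed and $v:=e^{\beta_0}-1$. Distances are measured in the sup-norm, and an edge is located at its midpoint.

\subsection{The finite-size criterion: definition and basic properties}\label{sec:criterion}

\paragraph{Edge states.}
Give each edge $e$ a state $\eta_e\in\{0,1,\dots,q\}$. State $0$ means that $e$ is closed, and state $j\geq1$ that it is open and has colour $j$. For a vertex $x$, define
\[
\mathsf w_x(\sigma_x,\eta):=\prod_{e\ni x}\big(\ind{\eta_e=0}+\sqrt v\,\ind{\eta_e=\sigma_x}\big),
\qquad
\mathsf w_x(\eta):=\sum_{\sigma_x=1}^q\mathsf w_x(\sigma_x,\eta).
\]
Summing $\prod_x\mathsf w_x(\sigma_x,\eta)$ over the state of an edge $xy$ produces the factor $1+v\ind{\sigma_x=\sigma_y}=\exp(\beta_0\ind{\sigma_x=\sigma_y})$. This is the Edwards--Sokal coupling~\cite{ES}.

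\paragraph{Blocks.}
The \emph{blocks} are the translates of $B=\{1,\dots,L\}^2$ by $L\bbZ^2$. We draw $B$ as the square $[\frac12,L+\frac12]^2$, so that a \emph{side} is shared by two blocks and a \emph{corner} by four. Edges with both endpoints in $B$ are \emph{inner}, and edges with exactly one are \emph{legs}. Each side carries $L$ legs, listed from left to right or from bottom to top. The \emph{block tensor} is
\[
T(\eta_{\rm S},\eta_{\rm N},\eta_{\rm W},\eta_{\rm E}):=\sum_{\text{states of inner edges}}\ \prod_{x\in B}\mathsf w_x(\eta),
\]
where the four arguments are the states of the legs on the four sides.

\paragraph{A norm on tensors.}
For a real tensor $F$ with four indices ranging over finite sets, put
\begin{equation}\label{eq:norm}
\|F\|_4^4:=\sum F(s,n,w,e)\,F(s',n',w,e)\,F(s,n,w',e')\,F(s',n',w',e'),
\end{equation}
where the sum is over all eight indices. This is the Schatten $4$-norm of $F$, seen as a matrix with rows $(s,n)$ and columns $(w,e)$. It is monotone on tensors with non-negative entries. The next lemma is a form of the chessboard estimate~\cite{FILS}.

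\begin{lemma}\label{lem:holder}
Let $N\geq2$. Place a real tensor $F_b$ on each cell $b$ of an $N\times N$ torus, and let $\calZ$ be the sum of $\prod_bF_b$ over the indices on all sides. Then $|\calZ|\leq\prod_b\|F_b\|_4$.
\end{lemma}

\begin{proof}
We apply twice the bound $|\tr(M_1\cdots M_N)|\leq\prod_k\|M_k\|_{\rm HS}$ for the Hilbert--Schmidt norm. First, $\calZ$ is the trace of a product of $N$ matrices, one per row. Second, the squared Hilbert--Schmidt norm of the row with tensors $F_1,\dots,F_N$ equals $\tr(M_1\cdots M_N)$, where
\[
M_k\big((w,w'),(e,e')\big)=\sum_{s,n}F_k(s,n,w,e)\,F_k(s,n,w',e').
\]
Finally, $\|M_k\|_{\rm HS}=\|F_k\|_4^2$.
\end{proof}

\begin{definition}
The criterion $\FC(L,\eps)$ holds if, for each $i\in I$, there exist a finite set $\Xi_i$, two functions $A_i^\rh,A_i^\rv:\Xi_i\times\{0,\dots,q\}^L\times\Xi_i\to[0,\infty)$, and two symmetric positive semi-definite matrices $u_i^\rh,u_i^\rv$ indexed by $\Xi_i$ and with non-negative entries, such that the following holds for $\#\in\{\rh,\rv\}$.
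\begin{enumerate}[label=\textbf{C\arabic*}]
\item\label{C1} The tensor $R:=T-\sum_{i\in I}T_i$ has non-negative entries and $\|R\|_4\leq\eps\|T\|_4$, where
\[
T_i:=\sum_{\xi_1,\dots,\xi_4\in\Xi_i}A_i^\rh(\xi_1,\eta_{\rm S},\xi_2)\,A_i^\rh(\xi_3,\eta_{\rm N},\xi_4)\,A_i^\rv(\xi_1,\eta_{\rm W},\xi_3)\,A_i^\rv(\xi_2,\eta_{\rm E},\xi_4).
\]
\item\label{C2} For all $x=(\xi,\bar\xi)$ and $y=(\xi',\bar\xi')$ in $\Xi_i^2$,
\[
u_i^\#(x)u_i^\#(y)\ \leq\ E_i^\#(x,y):=\sum_{\eta}A_i^\#(\xi,\eta,\xi')\,A_i^\#(\bar\xi,\eta,\bar\xi')\ \leq\ (1+\eps)\,u_i^\#(x)u_i^\#(y).
\]
\item\label{C3} For each $\eta$, the function $A_i^\#(\cdot,\eta,\cdot)$ is non-zero for at most one $i$.
\item\label{C4} The number $\theta_i:=\tr\big[(u_i^\rh u_i^\rv)^2\big]$ is positive.
\end{enumerate}
\end{definition}

Thus $T_i$ has one hidden variable at each corner of the block. Gluing two copies of $T_i$ along a side creates the kernel $E_i^\#$, and \ref{C2} says that the two ends of the side almost decouple. If they decoupled exactly, a network of copies of $T_i$ would split into one factor $\theta_i$ per corner.

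To realise exact decoupling by tensors, we add the elements of $\{i\}\times\Xi_i^2$, for $i\in I$, as new values of the index on a side, and set
\[
\hat A_i^\#\big(\xi,(i,\alpha,\alpha'),\xi'\big):=(u_i^\#)^{1/2}(\xi,\alpha)\cdot(u_i^\#)^{1/2}(\xi',\alpha'),
\]
with the matrix square root. All tensors are extended by zero. Gluing two copies of $\hat A_i^\#$ gives exactly $u_i^\#(x)u_i^\#(y)$. A \emph{variant} of $T_i$ is obtained by replacing some of its four factors $A$ by $\hat A$. The variant with all four replaced is denoted by $\hat T_i$.

\begin{lemma}\label{lem:variant}
Under $\FC(L,\eps)$, we have $\|\hat T_i\|_4=\theta_i$. The tensor $T_i$ and all its variants have norm at most $(1+\eps)^2\theta_i$.
\end{lemma}

\begin{proof}
In~\eqref{eq:norm}, sum first over the eight side indices. For $\hat T_i$, each of them gives $u_i^\#(x)u_i^\#(y)$. The sum over the hidden variables then splits into four factors $\theta_i$. For the other tensors, some of the eight kernels are $E_i^\#$ instead, and we use \ref{C2}.
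\end{proof}

\subsection{Contour models}\label{sec:contours}

In this subsection, two sites of $\bbZ^2$ are adjacent if they are at sup-distance $1$, and $\partial V$ is the set of sites outside $V$ adjacent to $V$. A \emph{contour} $Y$ is a finite non-empty connected set $S$, called its support, together with a label in $I$ for each component of $\bbZ^2\setminus S$. Its \emph{type} is the label of the infinite component. Let $\Int_jY$ be the union of the finite components labelled $j$, and put
\[
\Int Y:=\textstyle\bigcup_j\Int_jY,\qquad \bar Y:=S\cup\Int Y,\qquad |Y|:=|S|.
\]
We say that $Y$ is \emph{in} $V$ if $\bar Y\cup\partial\bar Y\subset V$. Given weights $\theta_i$ and $\rho(Y)$, define recursively
\begin{equation}\label{eq:contour}
\calZ_i(V):=\sum_\Gamma\theta_i^{|V\setminus\bar\Gamma|}\prod_{Y\in\Gamma}\Theta(Y),
\qquad
\Theta(Y):=\rho(Y)\prod_{j\in I}\calZ_j(\Int_jY).
\end{equation}
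Here $\Gamma$ runs over families of contours of type $i$ in $V$ whose sets $\bar Y$ are at mutual distance at least $2$, and $\bar\Gamma$ is the union of these sets. Unfolding the recursion gives the usual sum over families of contours with matching labels.

\begin{proposition}\label{prop:PS}
There exists $\tau=\tau(|I|)$ with the following property. Let $\theta_i>0$ and $\max_i\theta_i=1$. Let the weights $\rho(Y)$ be real, translation-invariant and $C^1$ in a parameter from an open subset of a Banach space, with
\[
|\rho(Y)|\leq e^{-\tau|Y|}\qquad\text{and}\qquad\|D\rho(Y)\|\leq e^{-\tau|Y|}.
\]
Then there are $C^1$ functions $(g_i)_{i\in I}$ such that, whenever $g_i=\max_jg_j$, one has $|\log\calZ_i(V)-g_i|V||\leq|\partial V|$ for all finite $V$.
\end{proposition}

This is a standard form of Pirogov--Sinai theory~\cite{Zah,BI,FV}. Since we need signed weights and an infinite-dimensional parameter, a proof is given in Appendix~\ref{sec:PS}.

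\subsection{Contour expansion: proof of Theorem~\ref{thm:diagram}}

\begin{lemma}\label{lem:pressure}
There exist $\eps=\eps(q)>0$ and $L_0=L_0(q,a)$ such that $\FC(L,\eps)$, for a single $L\geq L_0$, implies the following: in a ball around $0$, the pressure $\psi(\beta_0,\cdot)$ is the maximum of $C^1$ functions $(f_i)_{i\in I}$.
\end{lemma}

\begin{proof}
Multiplying all $\mathsf w_x$ by a constant shifts the pressure by a constant and preserves the criterion, after rescaling $A_i^\#$ and $u_i^\#$. So we may assume that $\max_i\theta_i=1$. Take $\eps\leq\frac12$. By \ref{C1} and Lemma~\ref{lem:variant}, $\|T\|_4\leq\eps\|T\|_4+(1+\eps)^2|I|$, whence
\begin{equation}\label{eq:Tnorm}
\|T\|_4\leq5|I|.
\end{equation}

\medskip\noindent\textbf{Step 1: boundary conditions.}
Let $\Lambda$ be a square of $N\times N$ blocks and $i\in I$. Give the label $i$ to all blocks outside $\Lambda$, and a hidden variable to each of them at each of its corners on the boundary of $\Lambda$. Take a factor $A_i^\#$ for each side on this boundary. Take also a factor $u_i^\#$ for each side that separates two outside blocks and ends on this boundary. Let $b_i(\eta)\geq0$ be the sum of the product of these factors over the hidden variables, and define
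\begin{equation}\label{eq:frame}
Z^i_\Lambda:=\sum_{\sigma,\eta}b_i(\eta)\prod_{x\in\Lambda}\mathsf w_x(\sigma_x,\eta)\prod_{X\subset\Lambda}e^{\Phi_X(\sigma)}.
\end{equation}
For fixed $L$, the non-zero values of $b_i$ are $e^{O(N)}$. By \ref{C1}, \ref{C2} and \ref{C4}, $b_i(\eta)>0$ for some $\eta$ of positive weight. Changing the spins along the boundary of $\Lambda$ changes the exponent in~\eqref{eq:potts} by $O(N)$. Hence $|\Lambda|^{-1}\log Z^i_\Lambda$ converges to the pressure, for every $i$.

\medskip\noindent\textbf{Step 2: expansion.}
We expand~\eqref{eq:frame} in three stages, and call the error terms \emph{flaws}.
\begin{itemize}
\item Write $e^{\Phi_X}=1+(e^{\Phi_X}-1)$. If the second term is chosen, then $X$ is a flaw and the blocks that meet $X$ are \emph{active}.
\item In every other block of $\Lambda$, sum over spins and inner edges and write $T=R+\sum_jT_j$. If $R$ is chosen, the block is a flaw. If $T_j$ is chosen, the block gets the label $j$.
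\item On each side of a block of $\Lambda$ that separates two labelled blocks, sum over the states of the legs. By \ref{C3}, the result vanishes unless the labels agree. If both equal $j$, write $E_j^\#=u_j^\#\otimes u_j^\#+(E_j^\#-u_j^\#\otimes u_j^\#)$. If the second term is chosen, the side is a flaw.
\end{itemize}
The corners of a flaw are, respectively, the corners of the blocks meeting $X$, the four corners of the block, or the two ends of the side. Identify the set of all corners with $\bbZ^2$, with adjacency as in Section~\ref{sec:contours}. The corners of a flaw form a connected set.

Call a corner \emph{correct} if it belongs to no flaw. The four blocks at a correct corner have the same label $j$, and the sum over the four hidden variables at this corner factors out and equals $\theta_j$. Two adjacent correct corners share a block, so they have the same label.

Let $S$ be a component of the set of incorrect corners. In each component of the complement of $S$, the corners adjacent to $S$ are correct and form a connected set~\cite{Tim}, so they have a common label. This turns $S$ into a contour $Y$. Every remaining factor involves only variables at one corner, or at the corners and sides of one flaw and in its active blocks. Therefore the weight of a term factorises over contours. Given the contours, the flaws and the remaining labels are chosen independently for each of them. Let $\rho(Y)$ be the sum over these choices of the factor attached to $Y$. It is real and translation-invariant, and
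\begin{equation}\label{eq:identity}
\calZ_i(V)=\theta_i^{4N+8}\,Z^i_\Lambda,
\end{equation}
where $V$ consists of the corners of the blocks of $\Lambda$ and the $4N+8$ corners adjacent to them.

\medskip\noindent\textbf{Step 3: the Peierls bound.}
Here we allow $\Phi$ to be complex, with $\|\Phi\|\leq1$. For a flaw $o$, set $\eps_o:=2\|\Phi_X\|_\infty$ if $o=X$, and $\eps_o:=\eps$ otherwise. Consider one term $\rho'$ of $\rho(Y)$. Place it on a large torus of blocks, and fill each component of the complement of $S$ with correct corners of the appropriate label $j(c)$. The resulting weight is $\rho'\prod_{c\notin S}\theta_{j(c)}$.

Bound $|e^{\Phi_X}-1|$ by $\eps_X$, and the kernel of a flawed side by $\eps\,u_j^\#\otimes u_j^\#$. This is allowed because all other factors are non-negative. What remains is a network as in Lemma~\ref{lem:holder}. It has $T$ on active blocks, $R$ on flawed blocks, and on each block labelled $j$ the variant of $T_j$ with hats on the sides shared with labelled blocks.

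Match each block with its lower left corner. A block with no corner in $S$ carries $\hat T_j$, and its norm cancels the factor $\theta_j$ exactly. There are at most $4|S|$ other blocks. For those whose lower left corner is correct, the ratio of the norm to $\theta_j$ is at most $(1+\eps)^2$. The rest have norm at most $5|I|$, and at most $5\eps|I|$ if flawed, by Lemma~\ref{lem:variant} and~\eqref{eq:Tnorm}. Hence
\[
|\rho'|\leq(5|I|)^{4|S|}\prod_o\eps_o .
\]

It remains to sum over terms. Let $n(o)$ be the number of corners of $o$. A connected set $X$ is covered by a walk through at most $2|X|$ vertices. Any $L$ consecutive vertices of the walk lie in a $2\times2$ array of blocks, so $n(X)\leq9+18|X|/L$. Thus, for $\kappa>0$, $L\geq18\kappa/a$ and any corner $c$,
\begin{equation}\label{eq:small}
\sum_{o\ni c}\eps_o\,e^{\kappa n(o)}\leq8\eps e^{4\kappa}+8L^2e^{9\kappa}\|\Phi\|.
\end{equation}
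Suppose that the right-hand side is at most $1$. The flaws cover $S$, and there are at most $|I|^{4|S|}$ choices of labels. Therefore
\[
|\rho(Y)|\leq(5|I|^2)^{4|S|}\,e^{-\kappa|S|}\prod_{o\subset S}\big(1+\eps_oe^{\kappa n(o)}\big)\leq(5|I|^2)^{4|S|}\,e^{-(\kappa-1)|S|}.
\]
Choose $\kappa=\kappa(q)$ so that this is at most $e^{-\tau|Y|}$. Set $\eps:=e^{-4\kappa}/16$ and $L_0:=18\kappa/a$. Given $L$, the right-hand side of~\eqref{eq:small} is at most $1$ whenever $\|\Phi\|\leq2r$, where $r:=e^{-9\kappa}/(32L^2)$.

The weight $\rho(Y)$ is an entire function of $\Phi$. By Cauchy's estimate, its derivative with respect to $\Phi/r$ has norm at most $e^{-\tau|Y|}$ when $\|\Phi\|<r$. So Proposition~\ref{prop:PS} applies. By~\eqref{eq:identity} and Step~1, the pressure equals $\max_ig_i/L^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diagram}]
Proposition~\ref{prop:criterion} and Lemma~\ref{lem:pressure} give (i). Call $i$ \emph{stable} at $\Phi$ if $f_i(\Phi)=\psi(\beta_0,\Phi)$. Let $\calG(\Phi)$ be the set of translation-invariant Gibbs measures. It is compact and convex, its extreme points are the phases, and the right derivative of the pressure in a direction $\Psi$ equals $\max_{\mu\in\calG(\Phi)}\mu(\Psi)$~\cite[Chapters~14 and~16]{Geo}. By (i), this derivative is also the maximum of $Df_i(\Phi)\Psi$ over stable $i$. A compact convex set is determined by its support function, so
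\begin{equation}\label{eq:hull}
\calG(\Phi)=\mathrm{conv}\{Df_i(\Phi):\ i\text{ is stable at }\Phi\}.
\end{equation}
The set $\calG(0)$ has the $|I|$ distinct extreme points $\mu_i$. Hence all indices are stable at $0$ and, after relabelling, $Df_i(0)=\mu_i$. Distinct ergodic measures are linearly independent. By continuity, so are the $Df_i(\Phi)$ in a smaller ball. Then~\eqref{eq:hull} implies (ii).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:rule}}

Set $m^*:=\mu_1(\sigma_0=1)-\mu_2(\sigma_0=1)>0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:diagram} at $\beta_0=\beta_c$. For $i\geq1$, define
\begin{equation}\label{eq:G}
\begin{aligned}
G_i(\beta,\Phi)&:=(f_i-f_0)\big(\Phi+(\beta-\beta_c)\mathsf N\big)\\
&\phantom{:}=(\beta-\beta_c)\Delta+\mu_i(\Phi)-\mu_0(\Phi)+o\big(|\beta-\beta_c|+\|\Phi\|\big).
\end{aligned}
\end{equation}
Take $\delta$ so that $\partial_\beta G_i\geq\Delta/2$ when $|\beta-\beta_c|\leq\delta$ and $\|\Phi\|\leq\delta$. For $\delta'$ small enough, $\max_iG_i(\cdot,\Phi)$ then has a unique zero $\beta_t$ in $(\beta_c-\delta,\beta_c+\delta)$, and $\beta_t-\beta_c=O(\|\Phi\|)$. Below $\beta_t$, only the index $0$ is stable. At $\beta_t$, the index $0$ and at least one other index are stable. The jump of $\partial_\beta\psi$ is the largest $\partial_\beta G_i$ over stable $i\geq1$. With~\eqref{eq:G}, this gives (i) and (ii).

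A permutation $\pi$ of the colours that preserves $\Phi$ permutes the phases. Since the phase with index $i$ is close to $\mu_i$, it is mapped to the phase with index $\pi(i)$. So the set of stable indices is invariant under $\pi$, which settles the symmetric case. For a field $h$, formula~\eqref{eq:G} gives $G_1-G_j=hm^*+o(|h|)$ at $\beta_t$, for $j\geq2$. Hence the stable indices are $0,1$ when $h>0$, and $0,2,\dots,q$ when $h<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rule}]
Consider the map $t\mapsto y=\big((f_i-f_q)(\Phi^t)\big)_{i\in I\setminus\{q\}}$. At $t=0$ and $\Phi=0$, we have $\partial y_i/\partial t_j=m^*\ind{i=j}$ for all $i\geq1$ and all $j$. If $0\in I$, we also have $\partial y_0/\partial t_0=-\Delta$. So the Jacobian is invertible. By the inverse function theorem with a parameter, there is a ball $\mathcal O$ on which, for all small $\Phi$, the map is a diffeomorphism onto a neighbourhood of $0$. Set $y_q:=0$. The set of stable indices equals $J$ exactly when the coordinates $(y_i)_{i\in J}$ are equal and exceed all the others. This defines a non-empty relatively open cone of codimension $|J|-1$, which is $\{0\}$ for $J=I$.
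\end{proof}

\section{Defects, couplings and input from FK-percolation}\label{sec:input}

In Sections~\ref{sec:input}--\ref{sec:proof}, we have $\Phi=0$. Constants $c,C>0$ depend only on $(q,\beta_0)$ and may change from line to line. We use two scales,
\[
\ell:=10k\qquad\text{and}\qquad L:=16Mk^3,
\]
where $M$ is an integer constant fixed in Section~\ref{sec:torus}. The symbol $o(1)$ refers to $k\to\infty$ and is uniform in all sets and configurations involved.

\subsection{FK-percolation}

The open edges of $\eta$ form an FK-percolation configuration with cluster weight $q$ and $p=v/(1+v)$. We use the domain Markov property, the comparison of boundary conditions, finite energy and planar duality, for which we refer to~\cite{Gri}. Let $\FK^{\rm f}$ and $\FK^{\rm w}$ be the free and wired infinite-volume measures. Both are tail-trivial.

\begin{proposition}[\cite{DGHMT,BD,DRT}]\label{prop:input}
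At a coexistence point, the following holds.
\begin{enumerate}[label=(\roman*)]
\item Under $\FK^{\rm w}$, the dual cluster of a given face has diameter at least $d$ with probability at most $Ce^{-cd}$. A given edge belongs to the infinite open cluster with probability $m>0$.
\item If $\beta_0=\beta_c$, then the same exponential bound holds under $\FK^{\rm f}$ for the open cluster of a given vertex.
\item If $\beta_0>\beta_c$, then the centre of a box of radius $d$ is dual-connected to its boundary with probability at most $Ce^{-cd}$, under any boundary conditions.
\end{enumerate}
\end{proposition}

\subsection{Defects}

Fix $i\in I$ and regard $\eta\equiv i$ as the ground state. Two edges are \emph{$i$-adjacent} if they share an endpoint, when $i=0$, and if they border a common face, when $i\geq1$. Consider a configuration on the edges incident to some set of vertices, such as a block, two blocks or a torus. Its \emph{$i$-defects} are the components of $\{e:\eta_e\neq i\}$ for $i$-adjacency, together with the states on them. For a family $\Pi$ of disjoint non-adjacent defects, let $z(\Pi)$ be the weight of the configuration whose defects are $\Pi$, divided by the weight of the ground state. Then
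\begin{equation}\label{eq:mult}
z(\Pi)=\prod_{\pi\in\Pi}z(\{\pi\}).
\end{equation}
Indeed, a vertex can be incident to two defects only if $i\geq1$, the defects contain two opposite edges, and the other two edges have state $i$. In that case, each of the two opposite edges multiplies $\mathsf w_x$ by $v^{-1/2}\ind{\eta_e=0}$, independently of the other.

For a finite set $H$ of edges of $\bbZ^2$, let $Z_i(H)$ be the sum of $z(\Pi)$ over all families in $H$. Let $\nu^i_H$ be the corresponding probability measure, under which $\eta\equiv i$ outside $H$. Its open edges in $H$ have the free FK law if $i=0$. If $i\geq1$, they have the FK law in which all endpoints of edges outside $H$ are wired together. The clusters of these endpoints have colour $i$, and we call them \emph{pinned}. In both cases, the unpinned clusters get independent uniform colours. In particular, the open edges are dominated by $\FK^{\rm f}$ if $i=0$, and dominate $\FK^{\rm w}$ if $i\geq1$.

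A \emph{hole} of a cluster is a component of its complement in the plane. If the cluster is open and has colour $i\geq1$, then every $i$-defect lies in a single hole. The faces along the boundary of a hole belong to one dual cluster.

\begin{lemma}\label{lem:decay}
For all $i\in I$ and $H$, the $\nu^i_H$-probability that a given edge lies in an $i$-defect, or in a finite open cluster, of diameter at least $d$ is at most $Ce^{-cd}$.
\end{lemma}

\begin{proof}
For $i=0$, defects are open clusters and we use Proposition~\ref{prop:input}(ii). For $i\geq1$, the edge lies in a hole of the infinite cluster with diameter $D\geq d$. So there is a dual cluster of diameter at least $D-1$ within distance $D$ of the edge. Apply Proposition~\ref{prop:input}(i) and sum over $D$ and over the position of this cluster.
\end{proof}

\begin{lemma}\label{lem:ratio}
Let $i\in I$, and let $K,K'\subset H$ be at distance at least $d\geq C$. Then
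\[
\left|\log\frac{Z_i(H\setminus(K\cup K'))\,Z_i(H)}{Z_i(H\setminus K)\,Z_i(H\setminus K')}\right|\leq C|K|e^{-cd}.
\]
\end{lemma}

\begin{proof}
For $e\in H$, set $p(H):=\nu^i_H(\eta_e=i)=Z_i(H\setminus\{e\})/Z_i(H)$. If $i=0$, this is the probability that $e$ is closed. If $i\geq1$, it is the mean of the increasing function $\ind{e\text{ open}}\big(\frac1q+\frac{q-1}q\ind{e\text{ pinned}}\big)$. By the comparison of boundary conditions, $p(H)$ is decreasing in $H$ in both cases.

Let $H_d$ be the set of edges of $H$ at distance less than $d$ from $e$. Condition on the defects that meet $H\setminus H_d$. By~\eqref{eq:mult}, the other defects have law $\nu^i_{H'}$ for some $H'\subset H_d$. Unless $e$ lies in one of the revealed defects, it has state $i$ with conditional probability at least $p(H_d)$. Lemma~\ref{lem:decay} yields
\[
(1-Ce^{-cd})\,p(H_d)\leq p(H)\leq p(H_d).
\]
So $\log p(H)$ changes by at most $Ce^{-cd}$ when $H$ is modified at distance at least $d$ from $e$. Now remove the edges of $K$ one at a time, from $H$ and from $H\setminus K'$.
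\end{proof}

\subsection{The type of a side}

For a configuration on the $L$ legs of a side, let $N_j$ be the number of legs of colour $j$. The side has \emph{type} $i\geq1$ if $N_i\geq N_j+mL/2$ for all colours $j\neq i$. If there is no such $i$, it has type $0$.

\begin{lemma}\label{lem:type}
For all $i\in I$ and $H$, with $\nu^i_H$-probability $1-o(1)$, a given side has type $i$ and keeps this type after any change of at most $mL/10$ of its legs.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:decay}, with probability $1-o(1)$, all unpinned clusters meeting the side have diameter at most $\ell$. Given such a set of open edges, their contribution to $N_j-N_{j'}$ has mean zero and variance at most $L(\ell+1)=o(L^2)$. By Chebyshev's inequality, all these contributions are smaller than $mL/10$ in absolute value with probability $1-o(1)$. This settles the case $i=0$. For $i\geq1$, the number of pinned legs dominates the number of legs in the infinite cluster under $\FK^{\rm w}$. By the ergodic theorem, it exceeds $9mL/10$ with probability $1-o(1)$.
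\end{proof}

\section{No long interfaces on the torus}\label{sec:torus}

Consider a configuration on the inner edges and legs of a block. A \emph{boundary defect} is a defect that contains a leg. The block is \emph{$i$-good} if all its boundary $i$-defects have diameter at most $\ell$ and its four sides have type $i$. These events are disjoint for different $i$. The block is \emph{bad} if it is not $i$-good for any $i\in I$. Let $\bbP$ be the law of $\eta$ on the torus of side $2L$.

\begin{proposition}\label{prop:torus}
We have $\bbP(B\text{ is bad})=o(1)$.
\end{proposition}

The main step concerns the loops that separate open clusters from dual clusters. Their diameters are measured after lifting to the plane. At $\beta_c$, neither long open paths nor long dual paths are unlikely. We use reflections to trap a long open path between two dual paths, where the free measure applies.

\begin{lemma}\label{lem:loops}
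For a suitable constant $M$, with $\bbP$-probability $1-o(1)$, all loops have diameter at most $\ell-2$.
\end{lemma}

\begin{proof}
For $\beta_0>\beta_c$, take $M=1$ and use Proposition~\ref{prop:input}(iii). Assume now that $\beta_0=\beta_c$.

\medskip\noindent\textbf{Step 1: thin windows.}
Call a rectangle of width $Mk$ and height $8k$ \emph{layered} if it has an open left-right crossing that lies between two dual left-right crossings. We claim that, for $M$ large enough and all large $k$, this has probability at most $e^{-k}$ under any boundary conditions.

Close the horizontal edges of the rectangle incident to its two vertical sides. By finite energy, this costs a factor $e^{Ck}$ with $C$ independent of $M$. It creates an open cluster of diameter at least $Mk-2$ that avoids the boundary of the rectangle. Given the clusters of the boundary, the rest of the configuration is dominated by $\FK^{\rm f}$. By Proposition~\ref{prop:input}(ii), the rectangle is layered with probability at most $CMk^2e^{Ck-cMk}$, which proves the claim.

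\medskip\noindent\textbf{Step 2: reflections.}
A loop of diameter larger than $\ell-2$ contains an arc from a point to the boundary of the box of radius $k+4$ around it. An open path and a dual path run along this arc. Up to a rotation, both therefore cross some rectangle $Q$ of width $k$ and height $4k$ from left to right, inside $Q$. The dual crossing joins the midpoints of two closed edges on the vertical sides of $Q$. Fix $Q$ and the four endpoints of the crossings, and let $\mathcal A$ be the corresponding event. The number of such events is polynomial in $k$.

The measure $\bbP$ is reflection positive for reflections in lines of vertices: given the spins and edge states on the two fixed lines, the two halves are independent mirror copies in law. By the chessboard estimate~\cite{FILS},
\[
\bbP(\mathcal A)\leq\bbP(\mathcal A^{\rm all})^{k^2/L^2},
\]
where $\mathcal A^{\rm all}$ is the event that the reflected copy of $\mathcal A$ occurs in each of the $L^2/k^2$ reflected copies of $Q$.

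On $\mathcal A^{\rm all}$, the endpoints of the crossings match, so every row of rectangles contains an open path and a dual path around the torus. Their vertical order alternates from row to row. We can thus pair consecutive rows so that, in each pair, the open paths lie between the dual ones. This gives $L^2/(8Mk^2)$ disjoint layered rectangles at deterministic positions. By Step~1,
\[
\bbP(\mathcal A)\leq\exp\Big(-k\cdot\frac{L^2}{8Mk^2}\cdot\frac{k^2}{L^2}\Big)=e^{-k/(8M)}.
\]
The union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
Let $\mathcal S_i$ be the event that all $i$-defects on the torus have diameter at most $\ell$. On the event of Lemma~\ref{lem:loops}, one cluster lies outside all loops, and its holes have diameter at most $\ell$. If this cluster is open and has colour $i$, then $\mathcal S_i$ occurs. If it is dual, then $\mathcal S_0$ occurs; for $\beta_0>\beta_c$, this case has probability $o(1)$ by Proposition~\ref{prop:input}(iii). Hence $\bbP(\bigcup_{i\in I}\mathcal S_i)=1-o(1)$.

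It remains to check the types. Fix $i\in I$, and condition on the $i$-defects that contain an edge at distance more than $2\ell$ from $B$. The other defects have law $\nu^i_H$ for some $H$. If the revealed defects have diameter at most $\ell$, they contain no leg of $B$. By Lemma~\ref{lem:type}, the probability that $\mathcal S_i$ occurs and some side of $B$ does not have type $i$ is $o(1)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:criterion}}\label{sec:proof}

Write $T=T^{\rm bad}+\sum_{i\in I}T_i^{\rm good}$, according to the status of the block. We first bring $T_i^{\rm good}$ to the form required in \ref{C1}, and then decouple the two ends of a side. Fix $i\in I$. We say defect and adjacent for $i$-defect and $i$-adjacent, and call a defect \emph{small} if its diameter is at most $\ell$.

\subsection{Factorisation of a good block}

A \emph{corner leg} is a leg within distance $4\ell$ of a corner. In an $i$-good block, split the family $\Pi$ of boundary defects into eight parts. For a corner $c$, let $\xi_c$ consist of the defects that contain a corner leg at $c$. For a side $s$, let $\zeta_s$ consist of the remaining defects that contain a leg of $s$. The family $\xi_c$ lies within distance $5\ell$ of $c$. The family $\zeta_s$ lies within distance $\ell$ of $s$ and at distance at least $3\ell$ from the other sides. So any two parts are at distance at least $2\ell$, unless they belong to a side and to one of its ends.

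Let $\Xi_i$ be the set of possible families $\xi_c$ with $z(\xi_c)>0$, including the empty family. The four corners are identified by the horizontal and vertical reflections of $B$.

Write $Z(\Pi):=Z_i(H)$, where $H$ is the set of inner edges of $B$ that neither belong nor are adjacent to $\Pi$. Let $w$ be the weight of the ground state in $B$. By~\eqref{eq:mult}, the configurations whose family of boundary defects is $\Pi$ have total weight $w\,z(\Pi)Z(\Pi)$.

Denote by $c,c'$ the ends of a side $s$. Since $L^2e^{-c\ell}=o(1)$, repeated use of Lemma~\ref{lem:ratio} gives
\[
Z(\Pi)=(1+o(1))\,Z\Big(\bigcup_c\xi_c\Big)\prod_s\frac{Z(\xi_c\cup\zeta_s\cup\xi_{c'})}{Z(\xi_c\cup\xi_{c'})}.
\]
By the same lemma, $Z(\cdot)/Z(\emptyset)$ is multiplicative over distinct corners, up to a factor $1+o(1)$. Hence
\begin{equation}\label{eq:face}
Z(\Pi)=(1+o(1))\,Z(\emptyset)\prod_s\frac{Z(\xi_c\cup\zeta_s\cup\xi_{c'})}{\sqrt{Z(\xi_c)Z(\xi_{c'})}}.
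\end{equation}
For a side $s$ of direction $\#$, with families $\xi,\xi'$ at its ends, define
\begin{equation}\label{eq:A}
A_i^\#(\xi,\eta,\xi'):=\gamma\,\ind{\eta\text{ has type }i}\,\sqrt{\frac{z(\xi)z(\xi')}{Z(\xi)Z(\xi')}}\ \sum_\zeta z(\zeta)\,Z(\xi\cup\zeta\cup\xi').
\end{equation}
The sum is over all possible families $\zeta_s=\zeta$ that are disjoint from and non-adjacent to $\xi\cup\xi'$, and for which $\xi\cup\zeta\cup\xi'$ induces $\eta$ on $s$. By reflection symmetry, opposite sides give the same function. By~\eqref{eq:face}, we can choose the constant $\gamma$, with $\gamma^4=(1-o(1))\,wZ(\emptyset)$, so that
\begin{equation}\label{eq:Ti}
(1-o(1))\,T_i^{\rm good}\leq T_i\leq T_i^{\rm good}\qquad\text{entrywise.}
\end{equation}

\subsection{Decoupling the ends of a side}

Write $\varnothing$ for the pair of empty families in $\Xi_i^2$.

\begin{lemma}\label{lem:side}
For $\#\in\{\rh,\rv\}$, there is a function $g:\Xi_i^2\to[0,\infty)$ with $g(\varnothing)>0$ such that $E_i^\#(x,y)=(1+o(1))\,g(x)g(y)$ for all $x,y$.
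\end{lemma}

\begin{proof}
Consider the domino formed by two blocks with a common side $s$. Let $\mathcal C(x,y)$ be the set of configurations of positive weight on the domino such that, in each of the two blocks:
\begin{itemize}
\item all boundary defects are small;
\item the families at the two ends of $s$ are those prescribed by $x$ and $y$;
\item all other boundary defects have their legs on $s$.
\end{itemize}
Let $W(x,y)$ be the total weight of the configurations in $\mathcal C(x,y)$ in which $s$ has type $i$, divided by the weight of the ground state. By~\eqref{eq:A}, $E_i^\#(x,y)=\alpha(x)\alpha(y)W(x,y)$ for a positive function $\alpha$. So it suffices to prove the statement for $W$.

Each defect of a block lies in a single defect of the domino. The latter can be long, since small defects of the two blocks can form a chain along $s$. Let $P$ and $P'$ be the families of defects of the domino that meet $x$ and $y$, respectively. Call a configuration \emph{short} if $P$ and $P'$ stay within distance $\ell^2$ of their respective ends of $s$.

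\medskip\noindent\textbf{Step 1: short configurations.}
The conditions that define $\mathcal C(x,y)$ can be checked separately on each defect of the domino. In a short configuration, $P$ and $P'$ therefore range independently over sets $\mathcal P(x)$ and $\mathcal P'(y)$, and $\mathcal P'(y)$ is the mirror image of $\mathcal P(y)$.

Let $H_0$ be the set of edges with both endpoints in the domino, except for the corner legs of $s$. Let $H(P\cup P')$ be the set of edges of $H_0$ that neither belong nor are adjacent to $P\cup P'$. The remaining defects lie in $H(P\cup P')$. Their only constraint is that the boundary defects they induce in the two blocks are small. Dropping this constraint gives the total weight
\[
\Sigma(x,y):=\sum_{P\in\mathcal P(x)}\ \sum_{P'\in\mathcal P'(y)}z(P)\,z(P')\,Z_i\big(H(P\cup P')\big).
\]
By Lemma~\ref{lem:decay}, the constraint has probability $1-o(1)$ under $\nu^i_{H(P\cup P')}$. The families $P,P'$ contain $O(\ell^2)=o(L)$ legs of $s$, so, by Lemma~\ref{lem:type}, $s$ has type $i$ with probability $1-o(1)$. Hence short configurations contribute $(1-o(1))\Sigma(x,y)$ to $W(x,y)$. By Lemma~\ref{lem:ratio} and symmetry,
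\[
\Sigma(x,y)=(1+o(1))\,g(x)g(y),\qquad g(x):=Z_i(H_0)^{-1/2}\sum_{P\in\mathcal P(x)}z(P)\,Z_i\big(H(P)\big).
\]
Note that $g(\varnothing)=Z_i(H_0)^{1/2}>0$.

\medskip\noindent\textbf{Step 2: surgery on the other configurations.}
Let $U$ be the set of edges whose distance to an end of $s$ lies in $[7\ell,7\ell+1]$. Given $\eta\in\mathcal C(x,y)$, set all edges of $U$ to state $i$. If $i\geq1$, also close every edge that has a colour different from $i$ and shares an endpoint with an edge of $U$. Call the result $\eta'$.

At each vertex, the open edges of $\eta'$ have the same colour, so $\eta'$ has positive weight. Moreover, $\{e:\eta'_e\neq i\}=\{e:\eta_e\neq i\}\setminus U$, and the defects prescribed by $x$ and $y$ are untouched. Hence $\eta'\in\mathcal C(x,y)$. No defect of $\eta'$ crosses $U$, so $\eta'$ is short. The surgery affects a fixed set of $O(\ell)$ edges. It is therefore at most $e^{C\ell}$-to-one and changes the weight by a factor of at most $e^{C\ell}$.

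If $\eta$ is not short, then $\eta'$ has a defect of diameter at least $\ell^2/2$ that belongs to neither of its families $P,P'$. By Lemma~\ref{lem:decay}, the configurations that are not short have total weight at most
\[
e^{C\ell}\cdot CL^2e^{-c\ell^2}\,\Sigma(x,y)=o(1)\,\Sigma(x,y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
We check the four conditions for large $k$. The sum~\eqref{eq:norm} glues four mirror copies of $B$ into the torus of side $2L$. By Proposition~\ref{prop:torus},
\[
\|T^{\rm bad}\|_4^4\leq\bbP(B\text{ is bad})\,\|T\|_4^4=o(1)\,\|T\|_4^4.
\]
By~\eqref{eq:Ti}, we have $0\leq R\leq T^{\rm bad}+o(1)\,T$, which gives \ref{C1}.

Define
\[
u_i^\#(\xi,\bar\xi):=\frac{\gamma'}{\sqrt{E_i^\#(\varnothing,\varnothing)}}\ \sum_\eta A_i^\#(\xi,\eta,\emptyset)\,A_i^\#(\bar\xi,\eta,\emptyset).
\]
This is a Gram matrix with non-negative entries. The sum equals $E_i^\#((\xi,\bar\xi),\varnothing)$, so $u_i^\#=(1+o(1))\gamma'g$ by Lemma~\ref{lem:side}. A suitable choice of $\gamma'=1-o(1)$ gives \ref{C2}. Condition \ref{C3} is ensured by the indicator in~\eqref{eq:A}. Finally, $\theta_i\geq u_i^\rh(\varnothing)^2u_i^\rv(\varnothing)^2>0$, which is \ref{C4}.
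\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:PS}}\label{sec:PS}

We follow Zahradn\'ik's truncation method~\cite{Zah}, with a smooth cut-off as in~\cite[Chapter~7]{FV}. Here $C$ depends only on $|I|$, and $\tau$ is large. There are at most $C^n$ contours of size $n$ whose support contains a given site. Moreover, $|\bar Y|\leq|Y|^2$, $|\partial\Int Y|\leq|Y|$ and $\sum_j|\partial\Int_jY|\leq8|Y|$.

\paragraph{Cluster expansion.}
Let $K(Y)$ be real translation-invariant weights with $|K(Y)|\leq e^{-\tau|Y|/2}$. Put
\[
\hat\calZ_i(V):=\theta_i^{|V|}\sum\prod_YK(Y),
\]
where the sum is over families of contours of type $i$ in $V$ with supports at mutual distance at least $2$. The cluster expansion (\cite{KP}, \cite[Chapters~5 and~7]{FV}) shows that $\hat\calZ_i(V)>0$ and gives numbers $g_i$ with
\begin{equation}\label{eq:CE}
|g_i-\log\theta_i|\leq1,\qquad\big|\log\hat\calZ_i(V)-g_i|V|\big|\leq|\partial V|.
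\end{equation}
The boundary term comes from the clusters in which some $\bar Y\cup\partial\bar Y$ meets $\partial V$, so $V$ need not be simply connected. If the weights of the contours in $V$ are $C^1$ with $\|DK(Y)\|\leq e^{-\tau|Y|/2}$, then $\|D\log\hat\calZ_i(V)\|\leq|V|$. If this holds for all contours, then $g_i$ is $C^1$.

\paragraph{Truncated weights.}
Set $C_0:=4+\log|I|$. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,C_0+1]$ and to $0$ on $[C_0+2,\infty)$. For $Y$ of type $i$, define by induction on $|\bar Y|$
\[
t(Y):=\frac1{|Y|}\log\frac{\sum_j\hat\calZ_j(\Int Y)}{\theta_i^{|Y|}\hat\calZ_i(\Int Y)},
\qquad
K(Y):=\frac{\chi(t(Y))\,\Theta(Y)}{\theta_i^{|Y|}\hat\calZ_i(\Int Y)}.
\]
As a safeguard, reset $K(Y)$ to $0$ if its absolute value exceeds $e^{-\tau|Y|/2}$. Then~\eqref{eq:CE} holds. Put $g:=\max_ig_i\in[-1,1]$ and $a_i:=g-g_i$. By~\eqref{eq:CE}, $t(Y)$ differs from $a_i|\bar Y|/|Y|$ by at most $C_0$. Hence
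\begin{equation}\label{eq:cutoff}
\chi(t(Y))\neq1\ \Longrightarrow\ a_i|Y|>1,
\qquad\quad
t(Y)\leq C_0+2\ \Longrightarrow\ \theta_i^{|Y|}\hat\calZ_i(\Int Y)\geq e^{g|\bar Y|-C|Y|}.
\end{equation}

\paragraph{Upper bound.}
We prove by induction on $|V|$ that the safeguard is not used for contours in $V$, and that
\begin{equation}\label{eq:upper}
|\calZ_i(V)|\leq e^{g|V|+|\partial V|}\qquad\text{for all }i\in I.
\end{equation}
For $Y$ in $V$, the induction hypothesis gives $|\Theta(Y)|\leq e^{g|\bar Y|-(\tau-9)|Y|}$. By~\eqref{eq:cutoff}, the safeguard is not used. Resumming inside the external contours, we see that $\hat\calZ_i(V)$ is given by~\eqref{eq:contour} with $\chi(t(Y))\Theta(Y)$ in place of $\Theta(Y)$. Writing $1=\chi+(1-\chi)$ in~\eqref{eq:contour}, we obtain
\[
\calZ_i(V)=\sum_\Gamma\hat\calZ_i(V\setminus\bar\Gamma)\prod_{Y\in\Gamma}\big(1-\chi(t(Y))\big)\Theta(Y).
\]
If $a_i=0$, only $\Gamma=\emptyset$ contributes. Then $\calZ_i(V)=\hat\calZ_i(V)$, and~\eqref{eq:CE} gives both~\eqref{eq:upper} and the estimate claimed in the proposition.

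If $a_i>0$, we get $|\calZ_i(V)|\leq e^{g|V|+|\partial V|}F(V)$, where
\[
F(V):=\sum_\Gamma e^{-a_i|V\setminus\bar\Gamma|}\prod_{Y\in\Gamma}e^{-(\tau-10)|Y|},
\]
and now $\Gamma$ runs over all families with disjoint sets $\bar Y\subset V$ and $|Y|>1/a_i$. The lexicographically first site of $V$ is either outside $\bar\Gamma$ or in the support of a contour of $\Gamma$. Moreover,
\[
e^{-a_i}+\sum_{Y\ni0,\ |Y|>1/a_i}e^{-(\tau-10)|Y|}\leq e^{-a_i}+e^{-\max(1,1/a_i)}\leq1.
\]
By induction on $|V|$, we get $F(V)\leq1$, and~\eqref{eq:upper} follows.

\paragraph{Regularity.}
Differentiating~\eqref{eq:contour} gives $D\calZ_i(V)=\sum_YD\Theta(Y)\,\calZ_i(V\setminus\bar Y)$, where $Y$ runs over contours of type $i$ in $V$. Together with~\eqref{eq:upper}, this yields by induction on $|V|$
\[
\|D\Theta(Y)\|\leq(1+|Y|^2)\,e^{g|\bar Y|-(\tau-9)|Y|},
\qquad
\|D\calZ_i(V)\|\leq|V|\,e^{g|V|+|\partial V|}.
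\]
Finally, we show by induction on $|\bar Y|$ that $K(Y)$ is $C^1$ and $\|DK(Y)\|\leq e^{-\tau|Y|/2}$. The first claim holds because the safeguard is never used. The induction hypothesis gives $\|D\log\hat\calZ_j(\Int Y)\|\leq|Y|^2$, and so $\|Dt(Y)\|\leq2|Y|$. The derivative of $K(Y)$ vanishes unless $t(Y)\leq C_0+2$. In that case,~\eqref{eq:cutoff} gives
\[
\|DK(Y)\|\leq C|Y|^2e^{-(\tau-C)|Y|}\leq e^{-\tau|Y|/2}.
\]
Hence all $g_i$ are $C^1$. \qed

\end{document}
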